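\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\Dcal{{\mathcal D}}
\newcommand\Fcal{{\mathcal F}}
\newcommand\Ical{{\mathcal I}}
\newcommand\Scal{{\mathcal S}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\RP{{\mathbb{RP}}}
\newcommand\CP{{\mathbb{CP}}}
\newcommand\Ztwo{{\mathbb Z}/2{\mathbb Z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Integral homology of patchworks and convexity]{Integral homology of patchworks and the convexity hypothesis in Viro's theorem}
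\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the convexity hypothesis cannot be removed from Viro's combinatorial patchworking theorem. For every sufficiently large $n$ and every degree $d\geq 3$, there is a hypersurface of $\mathbb{RP}^n$, patchworked from a unimodular triangulation, whose integral homology is not that of any non-singular real algebraic hypersurface of the same degree. This answers a question of Itenberg and Shustin.

We also show that, as $n$ grows, only a vanishing proportion of the homology groups of patchworks come from algebraic hypersurfaces. The main step is a construction of patchworks with prescribed torsion of doubly exponential order.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A {\em T-hypersurface} of degree $d$ is a piecewise linear hypersurface of $\RP^n$ built from a lattice triangulation of the $d$-th dilate of the standard $n$-simplex and a sign at each vertex. It is {\em primitive} if the triangulation is unimodular. Suppose the triangulation is {\em convex}, that is, its maximal simplices are the domains of linearity of a convex function. Then by Viro's combinatorial patchworking theorem \cite{Viro,GKZ}, the T-hypersurface is isotopic to the real part of a non-singular real algebraic hypersurface of degree $d$.

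The construction makes sense for every triangulation, and it is a long-standing problem whether convexity is needed for the conclusion. De Loera and Wicklin \cite{DW} studied the problem for curves, and Itenberg and Shustin \cite{IS} formulated it in every dimension. The latter authors realise each T-hypersurface as the real part of a {\em real C-hypersurface}, a conjugation invariant submanifold of $\CP^n$. They ask whether such a real part is always homeomorphic to that of a real algebraic hypersurface of the same degree \cite[Introduction, Question~2]{IS}. Our first main result gives a negative answer in every degree from three on.

\begin{maintheorem} \label{mainthm:nonalg}
Let $n\geq 10^6$ and $d\geq 3$. There is a primitive T-hypersurface $X\subset\RP^n$ of degree $d$ such that
$$H_\bullet(X;\ZZ)\not\cong H_\bullet(\RR V;\ZZ)$$
for every non-singular real algebraic hypersurface $V\subset\PP^n$ of degree $d$, and even for every such $V$ of degree at most $d+10^{-6}(n+d)$.
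\end{maintheorem}

In particular, $X$ is not isotopic, homeomorphic, or homotopy equivalent to any of these $\RR V$. It follows that Question~3 of \cite{IS}, on equivariant isotopy in $\CP^n$, has a negative answer too. We have made no attempt to optimise the constants. The case of curves remains open, see Remark~\ref{rem:open}.

T-hypersurfaces are hard to distinguish from algebraic ones because they obey the classical topological restrictions. Itenberg and Shustin \cite{IS} proved the Smith--Thom inequality and the Gudkov--Rokhlin congruence for them. Renaudineau and Shaw \cite{RS} bounded the individual mod $2$ Betti numbers of convex primitive T-hypersurfaces by Hodge numbers, using a filtration of the {\em sign cosheaf}, whose stalks are tope spaces of oriented matroids \cite{RRS}. Brugall\'e, L\'opez de Medrano, and Rau \cite{BLR} then showed that these bounds, as well as the equality between Euler characteristic and signature, hold without convexity. With a view to the integral homology of patchworks, Shaw and Yuen \cite{SY} lifted the filtration to $\ZZ$-coefficients. Theorem~\ref{mainthm:nonalg} shows that integral homology detects a difference which all of these mod $2$ restrictions miss.

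Some related non-realisability results are known in the presence of extra structure. Bertrand and Brugall\'e \cite{BB} patchworked real pseudoholomorphic curves in ruled surfaces whose position with respect to the ruling is not algebraically realisable. Celaya, Loho, and Yuen \cite{CLY} patchworked pseudohyperplane arrangements from triangulations of products of simplices, and non-convex triangulations can give non-realisable oriented matroids. There are also algebraic curves that are not primitive T-curves, already in degree eight \cite{Limits}. As far as we know, no T-hypersurface of $\RP^n$, primitive or not, had been shown to have a non-algebraic isotopy type.

We deduce Theorem~\ref{mainthm:nonalg} from a count. Let $T(n,d)$ be the number of isomorphism classes of graded groups that occur as the integral homology of a primitive T-hypersurface of degree $d$ in $\RP^n$. Let $A(n,d)$ be the corresponding number for the real parts of non-singular real algebraic hypersurfaces, and write
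$$N=N(n,d)=\binom{n+d}{n}.$$

\begin{maintheorem} \label{mainthm:count}
Let $n\geq 10^6$ and $d\geq 3$. Then
$$\log_2 T(n,d)\geq 2^{n/100}N, \qquad\text{whereas}\qquad \log_2 A(n,d)\leq n^2N.$$
\end{maintheorem}

A unimodular triangulation has $d^n$ maximal simplices, so $T(n,d)\leq 2^NN^{(n+1)d^n}$. Hence for fixed $d\geq 3$ the number $T(n,d)$ is doubly exponential in $n$, while $A(n,d)$ is at most exponential in a polynomial of $n$.

Proving non-realisability by counting goes back to the work of Goodman and Pollack \cite{GP}, Alon \cite{Alon}, and Kalai \cite{Kalai88} on oriented matroids and spheres. Santos \cite{Santos} made a similar comparison for triangulations of products of simplices. In our setting it is not enough to have many triangulations, since the manifolds they produce must be told apart. We do this by prescribing their torsion.

\begin{maintheorem} \label{mainthm:torsion}
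Let $n\geq 10^6$ and $d\geq 3$, and set
$$\ell=\Big\lceil \frac{d}{2n}\Big\rceil,\qquad L=2^{n/90}\ell,\qquad \kappa=\Big\lceil \frac{N}{n^{23}\ell}\Big\rceil .$$
There is an integer $q=q(n,d)$ with the following property. For any positive integers $p_1,\ldots,p_\kappa<2^L$, there is a primitive T-hypersurface $X\subset\RP^n$ of degree $d$ such that $\bigoplus_{i=1}^\kappa \ZZ/p_i\ZZ$ is a direct summand of $H_q(X;\ZZ)$.
\end{maintheorem}

For abstract simplicial complexes, torsion of doubly exponential order was found by Kalai \cite{Kalai83}. Newman \cite{Newman1,Newman2} prescribed such torsion by means of binary expansions and used it to count homotopy types, and we borrow this idea. Our task is to make such complexes appear inside unimodular triangulations of a simplex of size as small as three, in such a way that their torsion survives in the patchwork.

In Section~\ref{sec:stacks} we encode cyclic groups by families of $r$-subsets of an $m$-set. In Section~\ref{sec:necklace} we construct a configuration of lattice points with one independent flip for each $r$-subset, so that every family is realised by a unimodular triangulation. Section~\ref{sec:packing} packs many copies of this configuration into the simplex and proves Theorem~\ref{mainthm:torsion}. Section~\ref{sec:count} contains the comparison with algebraic hypersurfaces.

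\section{Background}

Homology has $\ZZ$-coefficients unless others are indicated. We write $[m]=\{1,\ldots,m\}$, and $[x\geq\theta]$ stands for $1$ if $x\geq \theta$ and for $0$ otherwise. For a polyhedral complex $\Dcal$ and a set $U$ of its vertices, $\Dcal[U]$ is the subcomplex formed by the cells all of whose vertices are in $U$. A lattice simplex of any dimension is {\em unimodular} if its vertices affinely generate the lattice points of its affine span. A triangulation is unimodular if all of its simplices are.

\subsection{T-Hypersurfaces}

Let $\Delta=\Delta^n_d=\{x\in\RR_{\geq 0}^n: x_1+\ldots+x_n\leq d\}$. Let $\Gamma$ be a lattice triangulation of $\Delta$, and let $\varepsilon$ be a function from its vertices to $\{\pm1\}$. The reflections of $\Gamma$ in the coordinate hyperplanes triangulate a cross-polytope, and we extend $\varepsilon$ by the rule
$$\varepsilon(e_1v_1,\ldots,e_nv_n)=e_1^{v_1}\cdots e_n^{v_n}\,\varepsilon(v),\qquad e_i=\pm 1.$$
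Extend $\varepsilon$ further to a function that is affine on each simplex. Identifying antipodal boundary points of the cross-polytope gives $\RP^n$.

\begin{definition}
The {\em T-hypersurface} $X(\Gamma,\varepsilon)$ is the image in $\RP^n$ of the zero set of $\varepsilon$.
\end{definition}

The simplex $\Delta$ and each of its reflections embed in $\RP^n$. The intersections of $X(\Gamma,\varepsilon)$ with the simplices give it the structure of a regular CW complex. The next lemma produces homology of a T-hypersurface from a single orthant, with no knowledge of the others.

\begin{lemma} \label{lem:orthant}
Let $X=X(\Gamma,\varepsilon)$, let $W$ be the set of positive vertices of $\Gamma$, and let $K=|\Gamma[W]|$. Suppose there is a subpolyhedron $K'$ with $K\cap\partial\Delta\subset K'\subset K$ whose connected components are contractible. Then $H_q(K)$ is a direct summand of $H_q(X)$ for every $q\geq 2$.
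\end{lemma}

\begin{proof}
Let $\Delta_\pm=\{x\in\Delta:\pm\varepsilon(x)\geq 0\}$ and $X_0=X\cap\Delta=\Delta_+\cap\Delta_-$. Define a retraction $\rho:\Delta_+\to K$ by setting the barycentric coordinates at the negative vertices to zero and renormalising. The point $\rho(x)$ lies in the smallest simplex containing $x$, so $\rho$ maps $\Delta_+\cap\partial\Delta$ into $K'$.

As $\Delta$ is contractible, the Mayer--Vietoris sequence gives $H_q(X_0)\cong H_q(\Delta_+)\oplus H_q(\Delta_-)$. Hence the map $H_q(K)\to H_q(\Delta_+)$ induced by inclusion lifts to a map $\iota:H_q(K)\to H_q(X_0)$, and $\rho_*\iota$ is the identity. Using excision, we form the composition
\begin{multline*}
H_q(K)\xrightarrow{\ \iota\ } H_q(X_0)\to H_q(X)\to H_q(X,X\setminus\operatorname{int}\Delta)\\
\cong H_q(X_0,X_0\cap\partial\Delta)\xrightarrow{\ \rho_*\ }H_q(K,K').
\end{multline*}
This is the natural map $H_q(K)\to H_q(K,K')$, which is an isomorphism for $q\geq 2$.
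\end{proof}

The hypothesis of the lemma only involves the lattice simplex $\Delta$. From now on we use the coordinates $z_i=x_1+\ldots+x_i$, in which
$$\Delta_d^n=\{z\in\RR^n: 0\leq z_1\leq\ldots\leq z_n\leq d\}.$$

\subsection{Compressed Polytopes}

We refer to \cite{DRS,HPPS} for background on triangulations.

\begin{definition}
A lattice polytope $C$ is {\em compressed} if it is cut out of its affine span by inequalities $\lambda_i\geq 0$, where the $\lambda_i$ are affine functions with integer coefficients that are at most $1$ on $C$.
\end{definition}

Faces and products of compressed polytopes are compressed. The $\lambda_i$ embed $C$ in a unit cube, so every lattice point of $C$ is a vertex. We need two standard families of examples.

\begin{example} \label{ex:order}
Let $C$ be a polytope contained in a lattice translate of $[0,1]^n$ and defined by inequalities of the form $\pm z_i\leq c$ and $z_i-z_j\leq c$ with $c\in\ZZ$. The system is totally unimodular, so $C$ is a lattice polytope. After translating $C$ into $[0,1]^n$, it is cut out of its affine span by inequalities of the form $z_i\geq 0$, $z_i\leq 1$, and $z_i\leq z_j$. Thus it is compressed. The equations of an edge make some coordinates constant and all the others equal, so the endpoints of an edge differ by a vector in $\pm\{0,1\}^n$.
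\end{example}

\begin{example} \label{ex:product}
The vertices of a product of two unimodular simplices correspond to the edges of a complete bipartite graph. The affine dependencies of a set of vertices form the cycle space of the corresponding subgraph, where a cycle gives the alternating sum of its edges. Every affinely independent set of vertices spans a unimodular simplex \cite[Section~6.2]{DRS}. Consequently, if $C$ is the convex hull of any set of vertices, then each vertex of $C$ has lattice distance at most one from each facet of $C$. So $C$ is compressed.
\end{example}

Pulling triangulations of compressed polytopes are well known to be unimodular, see \cite{HPPS}. We use a relative version of this fact, in which the given triangulation need not be convex.

\begin{lemma} \label{lem:extension}
Let $\Dcal$ be a polyhedral complex with compressed cells, let $U$ be a set of its vertices, and let $\Gamma_0$ be a unimodular triangulation refining $\Dcal[U]$. Then there is a unimodular triangulation $\Gamma$ refining $\Dcal$ such that $\Gamma[U]=\Gamma_0$.
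\end{lemma}

\begin{proof}
Order the vertices outside of $U$. We define a triangulation $\Gamma_C$ of each cell $C$ by induction on dimension. If $C\in\Dcal[U]$, it is the restriction of $\Gamma_0$. Otherwise, let $v$ be the first vertex of $C$ outside of $U$, and take the cones with apex $v$ over the $\Gamma_F$, for all faces $F$ of $C$ that miss $v$.

The restriction of $\Gamma_C$ to a face $F$ is $\Gamma_F$. This is clear if $v\notin F$. If $v\in F$, it holds because $v$ is also the first vertex of $F$ outside of $U$. So the $\Gamma_C$ form a triangulation $\Gamma$. It is unimodular by induction, since $v$ has lattice distance one from each facet of $C$ that misses it. Finally, for $C\notin\Dcal[U]$, a simplex of $\Gamma_C$ with all vertices in $U$ misses $v$ and so lies in a proper face of $C$. By induction it belongs to $\Gamma_0$.
\end{proof}

\section{Cyclic Groups from Families of Subsets} \label{sec:stacks}

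This section is purely combinatorial. The groups defined here will appear as homology groups in Section~\ref{sec:necklace}.

\begin{definition} \label{def:stack}
A {\em stack} of type $(m,r)$ with $\ell$ layers consists of families $\Fcal_0,\ldots,\Fcal_{\ell-1}$ of $r$-subsets of $[m]$, together with $(r+1)$-subsets $R_1,\ldots,R_{\ell-1}$ of $[m]$. The {\em group} of the stack is the abelian group $G$ with a generator $g_{S,t}$ for each $r$-subset $S$ and each $0\leq t<\ell$, subject to the relations
\begin{enumerate}
\item $g_{S,t}=0$ if $S\notin\Fcal_t$;
\item $\sum_{j=0}^r(-1)^jg_{R\setminus i_j,t}=0$ for every subset $R=\{i_0<\ldots<i_r\}$ of $[m]$;
\item $g_{S,t-1}=g_{S,t}$ if $t\geq 1$ and $S\subset R_t$.
\end{enumerate}
\end{definition}

The group is easiest to compute through its dual description. Let $k=m-r$ and let $\Lambda$ be an abelian group. To a $\Lambda$-valued function $\varphi$ on the generators, associate the simplicial $(k-1)$-chains
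$$\zeta_t=\sum_S(-1)^{\sum_{i\in S}i}\,\varphi(g_{S,t})\cdot([m]\setminus S),$$
where simplices are oriented by the order of $[m]$. Relation (2) says that the coefficient of $[m]\setminus R$ in $\partial\zeta_t$ is zero. Therefore $\Hom(G,\Lambda)$ is identified, naturally in $\Lambda$, with the group of tuples $(\zeta_0,\ldots,\zeta_{\ell-1})$ of $(k-1)$-cycles such that
\begin{itemize}
\item $\zeta_t$ is supported on the complements of the members of $\Fcal_t$, and
\item $\zeta_{t-1}$ and $\zeta_t$ agree on all simplices containing $[m]\setminus R_t$.
\end{itemize}

\begin{example}
Take $(m,r)=(6,3)$ and a single layer, consisting of the complements of the ten triangles in the six-vertex triangulation of $\RP^2$. Then $\Hom(G,\Lambda)=H_2(\RP^2;\Lambda)$ for every $\Lambda$, so $G\cong\Ztwo$.
\end{example}

We will prove the following.

\begin{proposition} \label{prop:cyclic}
Let $s\geq 2$, $m=6s+8$, and $r=3s+7$. For every positive integer $p$ with $\log_2p<2^{s-1}\ell$, there is a stack of type $(m,r)$ with $\ell$ layers whose group is $\ZZ/p\ZZ$.
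\end{proposition}

For the rest of this section $s,m,r$ are as in the proposition, so $k=3s+1$.

\subsection{A Long Corridor}

Choose a Hamiltonian path along the edges of the cube $[0,3]^s$, and list the lattice points on it in order as $v_0,\ldots,v_J$, where $J=3(2^s-1)$. To $v_j$ we associate the set
$$\pi_j=\big\{(a,b,[(v_j)_a\geq b]) : a\in[s],\ b\in[3]\big\}\subset[s]\times[3]\times\{0,1\}.$$
It has $3s=k-1$ elements, and $|\pi_i\setminus\pi_j|=\|v_i-v_j\|_1$. Disjoint edges of the cube are at distance at least $3$, and consecutive edges of the path are perpendicular. Hence
\begin{equation} \label{eq:sparse}
|\pi_i\setminus\pi_j|=|i-j|\ \text{ if } |i-j|\leq 2,\qquad |\pi_i\setminus\pi_j|\geq 3\ \text{ if } |i-j|\geq 3.
\end{equation}
Let $\Pi$ be the simplicial complex with facets $\pi_0,\ldots,\pi_J$. Let $Y$ be the join of $\Pi$ with the complete bipartite graph on $\{\xi_1,\ldots,\xi_4\}\sqcup\{\eta_1,\ldots,\eta_4\}$. Then $Y$ has dimension $k$, and we identify its $6s+8$ vertices with $[m]$.

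\begin{lemma} \label{lem:corridor}
For every abelian group $\Lambda$, the boundary map is an isomorphism from $C_k(Y;\Lambda)$ onto the group of $(k-1)$-cycles of $Y$.
\end{lemma}

\begin{proof}
Put $\tau_j=\pi_{j-1}\cap\pi_j$. By (\ref{eq:sparse}), we have $\pi_{j-2}\cap\pi_j\subset\tau_j$, and $\pi_i\cap\pi_j$ has dimension at most $k-5$ for $i\leq j-3$. So the simplex $\pi_j$ meets the union of the earlier facets in a complex obtained from the simplex $\tau_j$ by adding cells of dimension at most $k-5$. That complex has no reduced homology in degrees $\geq k-4$. By Mayer--Vietoris and induction on $j$, we get $\widetilde H_i(\Pi;\Lambda)=0$ for $i\geq k-3$.

The bipartite graph is homotopy equivalent to a wedge of nine circles, so $\widetilde H_{i+2}(Y;\Lambda)\cong\widetilde H_i(\Pi;\Lambda)^{\oplus 9}$. Thus $H_k(Y;\Lambda)=H_{k-1}(Y;\Lambda)=0$, which is the claim.
\end{proof}

Orient the $\pi_j$ successively so that $\tau_j$ has opposite signs in $\partial\pi_{j-1}$ and $\partial\pi_j$. A $k$-chain of $Y$ is a sequence $C_0,\ldots,C_J$ of $4\times4$ matrices over $\Lambda$, where $C_j(a,b)$ is the coefficient of $\pi_j*[\xi_a,\eta_b]$. Up to sign, the coefficients of its boundary are
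\begin{itemize}
\item the $a$-th row sum of $C_j$ on $\pi_j*\xi_a$, and the $b$-th column sum on $\pi_j*\eta_b$;
\item $C_j(a,b)-C_{j-1}(a,b)$ on $\tau_j*[\xi_a,\eta_b]$;
\item $C_j(a,b)$ on $\tau*[\xi_a,\eta_b]$, for any facet $\tau$ of $\pi_j$ other than $\tau_j$ and $\tau_{j+1}$.
\end{itemize}
Here we used that, by (\ref{eq:sparse}), only consecutive $\pi_j$ share a facet. A facet $\tau$ as in the last item exists because $3s>2$.

Call a condition on the matrices {\em admissible} if it says that an entry, a row sum, or a column sum is zero, or that two consecutive matrices agree in a given entry. Each admissible condition says that the boundary vanishes on a certain $(k-1)$-simplex of $Y$. Given a list of admissible conditions, discard these simplices and let $\Fcal$ consist of the complements of the remaining $(k-1)$-simplices of $Y$. By Lemma~\ref{lem:corridor}, the cycles supported on complements of members of $\Fcal$ correspond exactly to the sequences of matrices satisfying the conditions.

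\subsection{Proof of Proposition~\ref{prop:cyclic}}

We specify each $\Fcal_t$ by a list of admissible conditions. Read the matrices of layer $t$ in the order $C_0,\ldots,C_J$ if $t$ is even, and in the opposite order if $t$ is odd. Let $R_t=[m]\setminus\pi_J$ for odd $t$ and $R_t=[m]\setminus\pi_0$ for even $t$. Then the agreement of $\zeta_{t-1}$ and $\zeta_t$ says that the last matrix of layer $t-1$ and the first matrix of layer $t$ have the same row and column sums. We will require both to be diagonal, so this says that they are equal.

Regard the diagonal entries of a matrix as four registers $\rho_1,\ldots,\rho_4$. For $I\subset[4]$ and $c\in[4]\setminus I$, the {\em instruction} $\rho_c\leftarrow\sum_{a\in I}\rho_a$ is the following list of admissible conditions on a matrix and its predecessor.
\begin{itemize}
\item The diagonal entries other than $(c,c)$ agree with those of the predecessor.
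\item The off-diagonal entries are zero, except possibly $(a,c)$ for $a\in I$.
\item The rows indexed by $I$ and the column $c$ sum to zero.
\end{itemize}
These conditions determine the matrix from the registers of its predecessor and put no constraint on the latter. Indeed, they give the entry $(a,c)$ the value $-\rho_a$ for $a\in I$, and the entry $(c,c)$ the value $\sum_{a\in I}\rho_a$.

Write $p$ in binary with $2^{s-1}\ell$ digits, most significant first, and distribute the digits in order, $2^{s-1}$ to each layer. To a digit $e\in\{0,1\}$ associate the three instructions
$$\rho_3\leftarrow\rho_2+e\rho_1,\qquad \rho_4\leftarrow\rho_2+\rho_3,\qquad \rho_2\leftarrow\rho_4 .$$
Together they preserve $\rho_1$ and replace $\rho_2$ by $2\rho_2+e\rho_1$. In each layer, require the first matrix to be diagonal, and let the next $3\cdot 2^{s-1}$ matrices carry out the instructions of its digits. Require each remaining matrix to be diagonal with the same registers as its predecessor. At least one matrix remains, since $J>3\cdot2^{s-1}$. Finally, impose $\rho_2=\rho_3=\rho_4=0$ on the first matrix of the first layer, and $\rho_2=0$ on the last matrix of the last layer.

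Without this final condition, the solutions are freely parametrised by the initial value $y$ of $\rho_1$, and the final value of $\rho_2$ is $py$. Therefore $\Hom(G,\Lambda)\cong\{y\in\Lambda:py=0\}$ naturally in $\Lambda$, and so $G\cong\ZZ/p\ZZ$. \qed

\section{Triangulations of the Necklace} \label{sec:necklace}

In this section we realise the group of any stack geometrically. We use a convex subdivision with many non-simplicial cells that can be triangulated independently. This is a familiar source of triangulations, see for instance \cite{NSW}. Our configuration was suggested by the star-shaped realisations of Bier spheres in \cite{JTZ}, but unlike those it has to fit in a simplex of size three.

Fix integers $1\leq r<m$ and $\nu\geq 7(2m+1)$. Let $\mu\in\{2m,2m+1\}$ have the parity of $\nu$, and set
$$M=\frac{\nu-\mu}{2}\geq 3\mu,\qquad q=M+r-1.$$

\subsection{The Necklace} \label{sec:config}

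Let $\sigma$ be the cyclic permutation of $\{0,\ldots,M\}$ that goes up through the even numbers and then down through the odd numbers, so that $|\sigma(j)-j|\leq 2$. Put $\theta_i=3i-\frac32$ and $j_i=6i-4$. The {\em necklace} $E$ consists of the following points $(x,y)$ of the plane:
\begin{align*}
&b_j=(j,j),\qquad c_j=(j,\sigma(j)) &&(0\leq j\leq M),\\
&a_i=(\theta_{2i-1},\theta_{2i}),\qquad a'_i=(j_i,\theta_{2i}),\qquad a''_i=(\theta_{2i-1},j_i+2) &&(1\leq i\leq m).
\end{align*}
Note that $c_{j_i}=(j_i,j_i+2)$, and that $|x-y|\leq 3$ on $E$. We write $B=\{b_0,\ldots,b_M\}$ and $A_S=\{a_i:i\in S\}$ for $S\subset[m]$, and we put $A=A_{[m]}$.

View $E$ as the edge set of a bipartite graph, in which $(x,y)$ joins a left vertex $x$ to a right vertex $y$. The $b_j$ and $c_j$ form a single cycle. For each $i$, the edges $a_i',a_i,a_i''$ form a path through two new vertices that joins the endpoints of $c_{j_i}$. Hence the cycle space has the basis
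$$\delta_0=\sum_{j}b_j-\sum_jc_j,\qquad \delta_i=a_i+c_{j_i}-a_i'-a_i''\quad(1\leq i\leq m).$$

Next we place $E$ in $\Delta^\nu_3$. Introduce affine coordinates $\alpha_j,\beta_j,\gamma_i$ on $\RR^\nu$ by
$$z=(\alpha_M,\ldots,\alpha_1,\ 1+\beta_M,\ldots,1+\beta_1,\ 2+\gamma_\mu,\ldots,2+\gamma_1),$$
and send $(x,y)\in E$ to the lattice point with
$$\alpha_j=[x\geq j],\qquad\beta_j=[y\geq j],\qquad
\gamma_i=\begin{cases}[x\geq\theta_i] & i\text{ odd},\\ [y\geq\theta_i] & i\text{ even}.\end{cases}$$
Call the $\alpha_j$ and the odd $\gamma_i$ the {\em $x$-coordinates}, and the others the {\em $y$-coordinates}. Each of the two groups is totally ordered by the {\em thresholds} $j$ and $\theta_i$. Let $\Sigma_x$ be the unimodular simplex on which the $x$-coordinates lie in $[0,1]$ and weakly decrease as the threshold increases. Define $\Sigma_y$ in the same way, and let
$$Q=\{z\in\Sigma_x\times\Sigma_y:\gamma_1\geq\gamma_2\geq\ldots\geq\gamma_\mu\}\subset\Delta_3^\nu.$$
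By Example~\ref{ex:order}, $Q$ is a lattice polytope. Its vertices are therefore among those of $\Sigma_x\times\Sigma_y$.

\begin{lemma} \label{lem:embedding}
The map above identifies $E$ with a set of vertices of $Q$, whose affine dependencies have the basis $\delta_0,\ldots,\delta_m$. The barycentre of $B$ lies in the interior of $\Delta^\nu_3$.
\end{lemma}

\begin{proof}
Every point of $E$ is sent to a vertex of $\Sigma_x\times\Sigma_y$. This vertex satisfies $\gamma_i\geq\gamma_{i+1}$, because $\theta_{i+1}=\theta_i+3$ and $|x-y|\leq 3$. Every non-zero value of $x$ on $E$ is the threshold of an $x$-coordinate, so distinct left vertices of the graph give distinct vertices of $\Sigma_x$. The same holds on the right, and the first claim follows from Example~\ref{ex:product}.

At the barycentre of $B$, a coordinate with threshold $\theta$ equals the proportion of the integers $0,\ldots,M$ that are at least $\theta$. Since $\theta_\mu<M$, each of the sequences $(\alpha_j)$, $(\beta_j)$, $(\gamma_i)$ is strictly decreasing with values in $(0,1)$. This means that $0<z_1<\ldots<z_\nu<3$.
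\end{proof}

\subsection{A Subdivision with Many Circuits}

For $S\subset[m]$, put $\delta_S=\delta_0+\sum_{i\in S}\delta_i$. The positive and negative supports of this dependency are
$$Z_S^+=B\cup A_S,\qquad Z_S^-=\{c_j: j\neq j_i\text{ for all }i\in S\}\cup\{a_i',a_i'':i\in S\}.$$
Let $\omega(a_i)=1$ and $\omega(b_0)=-r$, and let $\omega$ vanish on the rest of $E$. Give $\omega$ a very large value on the other vertices of $Q$, and let $\Scal$ be the subdivision of $Q$ induced by the lower convex hull of the graph of $\omega$. Its cells are compressed by Example~\ref{ex:product}. We identify cells with their vertex sets.

The cells of $\Scal[E]$ are the zero sets of the non-negative functions $w$ on $E$ for which $\omega-w$ is affine. By Lemma~\ref{lem:embedding}, the latter condition reads
\begin{align}
w(a_i)+w(c_{j_i})-w(a_i')-w(a_i'')&=1\qquad(1\leq i\leq m), \label{eq:bead}\\
\textstyle\sum_jw(c_j)-\sum_jw(b_j)&=r. \label{eq:long}
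\end{align}

\begin{lemma} \label{lem:cells}
The subdivision $\Scal$ has the following properties.
\begin{enumerate}
\item A cell of $\Scal[E]$ is either a simplex, or its affine dependencies are the multiples of a single $\delta_S$ with $|S|=r$.
\item If $|S|=r$, then $Z_S^+\cup Z_S^-$ is a cell. If $|S|>r$, then no cell of $\Scal[E]$ contains $Z_S^+$.
\item A non-empty subset of $A\cup B$ is a cell if and only if it contains no set $Z_S^+$ with $|S|=r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C$ be the zero set of $w$, let $S=\{i:a_i\in C\}$, and let $\sum_{i=0}^m t_i\delta_i$ be a dependency supported on $C$. The coefficient of $a_i$ is $t_i$, and that of $c_{j_i}$ is $t_i-t_0$. If $i\notin S$, then $t_i=0$. If $i\in S$, then $c_{j_i}\notin C$ by (\ref{eq:bead}), so $t_i=t_0$. Thus the dependency is $t_0\delta_S$. If $t_0\neq 0$, evaluating $w$ on $\delta_S$ gives $|S|-r=0$.

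(2) Suppose $|S|=r$. Set $w(c_{j_i})=1$ for $i\in S$, set $w(a_i)=3$ and $w(a_i')=w(a_i'')=1$ for $i\notin S$, and set $w=0$ elsewhere. This solves (\ref{eq:bead}) and (\ref{eq:long}), and its zero set is $Z_S^+\cup Z_S^-$. For any $S$, a non-negative solution vanishing on $Z_S^+$ has $w(c_{j_i})\geq 1$ for $i\in S$, so (\ref{eq:long}) forces $|S|\leq r$.

(3) Let $F\subset A\cup B$ and $S=\{i:a_i\in F\}$. We look for a solution that is zero on $F$ and positive elsewhere. For $i\in S$, equation (\ref{eq:bead}) can be solved in this way exactly when $w(c_{j_i})>1$. For $i\notin S$, it can be solved for every $w(c_{j_i})>0$. So the possible values of $\sum_jw(c_j)$ are the numbers greater than $|S|$. If $B\subset F$, then (\ref{eq:long}) can be satisfied exactly when $|S|<r$. Otherwise $\sum_jw(b_j)$ is an arbitrary positive number, and (\ref{eq:long}) can always be satisfied.
\end{proof}

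\begin{corollary} \label{coro:family}
For every family $\Fcal$ of $r$-subsets of $[m]$, there is a unimodular triangulation $\Gamma_\Fcal$ refining $\Scal[E]$ with the following property. The subsets of $A\cup B$ that are not simplices of $\Gamma_\Fcal$ are exactly the sets $B\cup A_S$ with $S\in\Fcal$ or $|S|>r$.
\end{corollary}

\begin{proof}
A cell whose only dependency is $\delta_S$ has two triangulations \cite[Section~2.4]{DRS}. The first consists of its subsets that do not contain $Z_S^+$, and the second of those that do not contain $Z_S^-$. Use the first if $S\in\Fcal$ and the second otherwise. The relative interiors of $\conv Z_S^+$ and $\conv Z_S^-$ meet, so a cell containing one of the two sets contains both. Hence these choices agree on common faces. The resulting triangulation is unimodular by Example~\ref{ex:product}, and it has the stated property by Lemma~\ref{lem:cells}.
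\end{proof}

\begin{remark}
This is the step at which convexity is lost. If $\Gamma_\Fcal$ is part of a convex triangulation with height function $\omega'$, then $S\in\Fcal$ if and only if $\omega'(\delta_0)+\sum_{i\in S}\omega'(\delta_i)>0$. Only $2^{O(m^2)}$ of the $2^{\binom mr}$ families are defined by a linear inequality in this way.
\end{remark}

\subsection{Realising a Stack}

Let $\Ical$ be the subdivision of $[0,2\ell-2]$ into unit intervals. For $\ell=1$ it is a point.

\begin{proposition} \label{prop:prism}
Let $G$ be the group of a stack of type $(m,r)$ with $\ell$ layers. There is a unimodular triangulation $\Gamma$ refining $Q\times\Ical$, and a set $W$ of its vertices, such that $K=|\Gamma[W]|$ has the following properties.
\begin{enumerate}
\item $H_q(K)\cong G$.
\item $K\cap(\partial\Delta^\nu_3\times\RR)$ is contained in a contractible subpolyhedron $K'$ of $K$.
\end{enumerate}
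\end{proposition}

\begin{proof}
The complex $\Scal\times\Ical$ has compressed cells. Let $U$ be the union of the sets $E\times\{2t\}$ for $0\leq t<\ell$ and $(B\cup A_{R_t})\times\{2t-1\}$ for $1\leq t<\ell$. Let $W\subset U$ consist of the points whose first component is in $A\cup B$.

The complex $(\Scal\times\Ical)[U]$ is the union of the complexes $\Scal[E]\times\{2t\}$ and of the prisms $F\times[2t-2,2t-1]$ and $F\times[2t-1,2t]$, where $F$ is a cell of $\Scal$ contained in $B\cup A_{R_t}$. The set $A\cup B$ is a matching in the bipartite graph, so it is affinely independent and each such $F$ is a simplex. Triangulate $\Scal[E]\times\{2t\}$ by $\Gamma_{\Fcal_t}$. Give the prisms their staircase triangulations with respect to a fixed order of $A\cup B$. These triangulations are unimodular and compatible, and we extend them to $\Gamma$ by Lemma~\ref{lem:extension}.

Let $\Xi$ be the contractible polyhedral complex formed by the simplices $\conv(A\cup B)\times\{2t\}$, the prisms $\conv(B\cup A_{R_t})\times[2t-2,2t]$, and their faces. By Lemma~\ref{lem:cells}(3) and Corollary~\ref{coro:family}, $K$ is the support of the subcomplex of $\Xi$ obtained by omitting the cells
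\begin{align*}
&\conv(B\cup A_S)\times\{2t\} &&\text{with } S\in\Fcal_t\text{ or }|S|>r,\\
&\conv(B\cup A_S)\times[2t-2,2t] &&\text{with } S\subset R_t\text{ and }|S|\geq r.
\end{align*}
We compute $H_q(K)\cong H_{q+1}(\Xi,K)$ with relative cellular chains. No omitted cell has dimension less than $M+r=q+1$. Those of dimension $q+1$ are indexed by the pairs $(S,t)$ with $S\in\Fcal_t$, and we call them $g_{S,t}$. The omitted cells of dimension $q+2$ are those of the first kind with $|S|=r+1$ and those of the second kind with $|S|=r$. Deleting a vertex of $B$ always gives a cell of $K$. So the relative boundaries of these cells are, up to sign, the relations (2) and (3) of Definition~\ref{def:stack}, with $g_{S,t}=0$ for $S\notin\Fcal_t$. This proves the first claim.

Let $K'$ be the union of the cells of $\Xi$ whose simplex factor does not contain $B$. Then $K'\subset K$. Each layer of $K'$ is the join of $\partial\conv B$ with $\conv A$, which is contractible. Consecutive layers are connected by a cylinder over the join of $\partial\conv B$ with $\conv A_{R_t}$, which is contractible as well. Hence $K'$ is homotopy equivalent to an interval.

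If $(z,h)\in K\setminus K'$, then $z$ is a convex combination of points of $A\cup B$ in which every point of $B$ has positive weight. So $z$ lies in the interior of $\Delta_3^\nu$ by Lemma~\ref{lem:embedding}. This proves the second claim.
\end{proof}

\section{Proof of Theorem~\ref{mainthm:torsion}} \label{sec:packing}

Let $n,d,\ell,L,\kappa$ be as in the theorem. Put $\nu=n$ if $d=3$ and $\nu=n-1$ if $d\geq4$, and set
$$s=\lfloor\nu/84\rfloor-2,\qquad m=6s+8,\qquad r=3s+7.$$
Then $7(2m+1)=84s+119\leq\nu$, so Section~\ref{sec:necklace} provides a polytope $Q\subset\Delta^\nu_3$ and an integer $q\geq 2$. Moreover $s-1\geq n/90$. By Proposition~\ref{prop:cyclic}, each $\ZZ/p_i\ZZ$ is therefore the group of a stack of type $(m,r)$ with $\ell$ layers.

Consider the arrangement in $\RR^n$ formed by the hyperplanes $z_i=c$ for all $i\in[n]$ and $c\in\ZZ$, together with the hyperplanes $z_i-z_j=c$ for $c\in\ZZ$ and distinct $i,j\leq\nu$ that both index $x$-coordinates, both index $y$-coordinates, or both index $\gamma$'s. It cuts $\Delta=\Delta^n_d$ into a polyhedral complex $\Dcal$ whose cells are as in Example~\ref{ex:order}.

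The inequalities defining $Q$ confine it to a unit cube and totally order each of the three groups of coordinates. So no hyperplane of the arrangement cuts it. If $d=3$, then $\ell=\kappa=1$, and $P_1:=Q$ is a cell of $\Dcal$. If $d\geq 4$, put
$$P=Q\times[3,2\ell+1],\qquad e=d-2\ell-2 .$$
The arrangement is invariant under $\ZZ^n$. Hence for every lattice point $u$ of $\Delta^n_e$, the prism $P+u\subset\Delta^n_{d-1}$ is the support of a subcomplex of $\Dcal$ which is a translate of $Q\times\Ical$. The next lemma selects many such prisms that are far apart in $\Dcal$.

\begin{lemma} \label{lem:packing}
Let $d\geq4$. There are $\kappa$ lattice points $u$ of $\Delta_e^n$ such that the prisms $P+u$ are pairwise disjoint and no edge of $\Dcal$ joins two of them.
\end{lemma}

\begin{proof}
Let $i_1,i_2,\ldots$ be the indices of the $x$-coordinates in order of increasing threshold. Colour $u\in\ZZ^n$ by the following data: the three moments $\sum_jj^au_{i_j}$ for $a=0,1,2$, taken modulo $3n^3$; the three analogous moments of the $y$-coordinates; and $u_n$ modulo $2\ell$.

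Let $u,u'$ have the same colour. Suppose that vertices $v\in P+u$ and $v'\in P+u'$ of $\Dcal$ are equal or adjacent. By Example~\ref{ex:order} and symmetry, we may assume that $\eta=v-v'$ lies in $\{0,1\}^n$. Then $w:=u-u'=\eta+\xi$, where $\xi$ is a difference of two lattice points of $P$. We show that $w=0$.

The sequence $(\xi_{i_j})_j$ is a difference of two vertices of $\Sigma_x$, so it is plus or minus the indicator function of an interval. Thus either $(w_{i_j})_j$ is non-negative, or it is non-positive on an interval and non-negative elsewhere. In both cases there is a real polynomial $\phi$ of degree at most two, with no integer roots, such that $\phi(j)w_{i_j}\geq 0$ for all $j$. The three moments of $w$ are divisible by $3n^3$ and have absolute value at most $2n^3$, so they vanish. Hence $\sum_j\phi(j)w_{i_j}=0$, which forces $w_{i_j}=0$ for all $j$. The same argument applies to the $y$-coordinates. Finally, $w_n$ is divisible by $2\ell$ and $|w_n|\leq 2\ell-1$, so $w=0$.

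It remains to find a large colour class in $\Delta^n_e$. If $\ell=1$, then $e=d-4$. If $\ell\geq2$, then $2\ell-2<d/n\leq 2(d-4)/n$. In both cases $e\geq(1-2/n)(d-4)$. So the number of lattice points of $\Delta_e^n$ is
$$\prod_{i=1}^n\frac{e+i}{i}\geq\Big(1-\frac2n\Big)^n\binom{n+d-4}{n}\geq\frac{N}{8(n+1)^4}.$$
There are $2\ell(3n^3)^6$ colours, and $16\cdot 3^6\,n^{18}(n+1)^4\leq n^{23}$. Hence some colour occurs at least $N/(n^{23}\ell)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:torsion}]
Let $P_1,\ldots,P_\kappa$ be the prisms of Lemma~\ref{lem:packing} if $d\geq4$, and recall that $P_1=Q$ if $d=3$. Let $U$ be the set of their lattice points. The graph of a polytope is connected, so every cell of $\Dcal[U]$ has its vertices in a single $P_i$, and therefore lies in it. Thus $\Dcal[U]$ is a disjoint union of $\kappa$ copies of $Q\times\Ical$.

On the $i$-th copy, take the triangulation and the vertex set $W_i$ given by Proposition~\ref{prop:prism} for a stack with group $\ZZ/p_i\ZZ$. Let $K_i'\subset K_i\subset P_i$ be the corresponding polyhedra. By Lemma~\ref{lem:extension}, these triangulations form the subcomplex $\Gamma[U]$ of a unimodular triangulation $\Gamma$ of $\Delta$. Let $\varepsilon$ be positive on $W=\bigcup_iW_i$ and negative on all other vertices. Then
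$$K=|\Gamma[W]|=\bigsqcup_iK_i,\qquad H_q(K)\cong\bigoplus_i\ZZ/p_i\ZZ.$$

We claim that $K_i\cap\partial\Delta\subset K_i'$. For $d=3$ this is Proposition~\ref{prop:prism}(2). For $d\geq 4$, a point of $K_i\setminus K_i'$ has the form $(z,h)+u$ with $u\in\Delta_e^n$ and
$$0<z_1<\ldots<z_{n-1}<3\leq h\leq2\ell+1.$$
Its coordinates are positive, strictly increasing, and at most $d-1$, so it is interior to $\Delta$. The theorem now follows from Lemma~\ref{lem:orthant} applied to $X(\Gamma,\varepsilon)$ and $K'=\bigsqcup_iK_i'$.
\end{proof}

\section{Comparison with Algebraic Hypersurfaces} \label{sec:count}

\subsection{An Upper Bound} \label{sec:upper}

Identify the space of real forms of degree $d$ in $n+1$ variables with $\RR^N$, and let $\Omega\subset\RR^N$ be the open set of forms with no singular point in $\RP^n$. By Ehresmann's theorem, the topology of the real zero set is constant on each connected component of $\Omega$. So $A(n,d)\leq b_0(\Omega)$.

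The classical estimate in terms of the degree of the discriminant gives $\log b_0(\Omega)=O(nN\log d)$; compare Orevkov and Kharlamov \cite{OK}. This would suffice for Theorem~\ref{mainthm:nonalg} unless $d$ is doubly exponentially large in $n$. To cover all degrees we need an auxiliary estimate without the factor $\log d$, and we include a proof. It uses the critical point method, and the idea of representing a component by a form that is locally farthest from the discriminant, as in Raffalli \cite{Raffalli}.

\begin{proposition} \label{prop:upper}
For all $n,d\geq1$ we have $b_0(\Omega)\leq(350\cdot4^n\,n!)^{N+1}$.
\end{proposition}

\begin{proof}
Let $\Phi(f,x)=|\nabla f(x)|^2$. This polynomial has degree $2$ in $f\in\RR^N$ and degree $2d-2$ in $x\in\RR^{n+1}$, and $f\in\Omega$ if and only if $\Phi(f,\cdot)>0$ on the unit sphere $S^n$. For a polynomial $g(x)$ of degree at most $4d$ and $c\in\RR^N$, put
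$$\psi_{g,c}(f)=\min_{x\in S^n}\big(\Phi(f,x)+g(x)\big)+\langle c,f\rangle-\tfrac14|f|^4.$$
The function $\psi_{0,0}$ is non-positive outside of $\Omega$ and outside of a large ball. It is positive on small positive multiples of any element of $\Omega$. As $\Omega$ is semialgebraic, it has finitely many components. Hence for all small enough $(g,c)$, every component contains a local maximum of $\psi_{g,c}$.

{\em Step 1: equations for a local maximum.} Let $f$ be a local maximum, and let $t$ be the minimum of $\Phi(f,\cdot)+g$ on $S^n$. Consider the compact set of vectors $\nabla_f\Phi(f,x)+c-|f|^2f$, where $x$ ranges over the points attaining this minimum. Its convex hull contains $0$, since otherwise $\psi_{g,c}$ would increase in a direction having positive inner product with all of them. By Carath\'eodory's theorem and Lagrange multipliers, there are $1\leq k\leq N+1$, points $x_1,\ldots,x_k$, and real numbers $\lambda_i,\mu_i$ such that
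\begin{gather}
|x_i|^2=1,\qquad \textstyle\sum_i\lambda_i=1, \label{eq:sys1}\\
\Phi(f,x_i)+g(x_i)=t,\qquad\nabla_x\Phi(f,x_i)+\nabla g(x_i)=\mu_ix_i, \label{eq:sys2}\\
\textstyle\sum_i\lambda_i\nabla_f\Phi(f,x_i)+c=|f|^2f, \label{eq:sys3}
\end{gather}
and such that the vectors $\nabla_f\Phi(f,x_i)$ are affinely independent. This is a system of $N+1+k(n+3)$ equations in as many unknowns $f,t,x_i,\lambda_i,\mu_i$.

Call a tuple $(x_1,\ldots,x_k)$ {\em separated} if there are polynomials $h_i$ of degree at most $2d-2$ with $h_i(x_i)=1$ and $h_i(x_j)=0$ for $j\neq i$. This is an open condition. The tuple above is separated, as one sees by composing $x\mapsto\nabla_f\Phi(f,x)$ with suitable affine functions.

{\em Step 2: transversality.} At a solution whose tuple is separated, the differential of the system with respect to the unknowns and $(g,c)$ together is surjective. Indeed, adding to $g$ the product of $h_i^2$ and an affine function changes the value and gradient of $g$ at $x_i$ arbitrarily, and changes neither at the other $x_j$. So $g$ controls (\ref{eq:sys2}) without affecting the other equations, and $c$ does the same for (\ref{eq:sys3}). The equations (\ref{eq:sys1}) have independent differentials in the $x_i$ and $\lambda_i$. By Sard's theorem, we can fix a small $(g,c)$ such that, for every $k$, all real solutions with separated tuple are non-degenerate.

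{\em Step 3: counting.} Replace each of the $N+1+2k$ scalar unknowns $y$ among $f,t,\lambda_i,\mu_i$ by $y_0+\tilde y^{\,d}$, where $y_0$ is a generic constant and $\tilde y$ is a new unknown. Every non-degenerate solution gives $d^{N+1+2k}$ isolated complex solutions of the new system. That system has $k$ equations of degree $2$, one of degree $d$, and $k(n+2)+N$ of degree at most $4d$. By B\'ezout's inequality, the number of non-degenerate solutions of the original system is at most
$$\frac{2^k\,d\,(4d)^{k(n+2)+N}}{d^{N+1+2k}}=4^Na^k,\qquad\text{where } a=32(4d)^n .$$
The points of a separated tuple are distinct. So permuting the indices gives $k!$ different solutions with the same $f$. Since $a\geq N+1$, we obtain
$$b_0(\Omega)\leq4^N\sum_{k=1}^{N+1}\frac{a^k}{k!}\leq4^N\Big(\frac{a}{N+1}\Big)^{N+1}\sum_{k\geq0}\frac{(N+1)^k}{k!}\leq\Big(\frac{4\mathrm{e}a}{N+1}\Big)^{N+1}.$$
The claim follows from $N\geq d^n/n!$ and $128\,\mathrm{e}<350$.
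\end{proof}

\subsection{Proof of Theorems~\ref{mainthm:nonalg} and \ref{mainthm:count}}

\begin{proof}[Proof of Theorem~\ref{mainthm:count}]
By Proposition~\ref{prop:upper}, for $n\geq10^6$ and every $d\geq 1$,
\begin{equation} \label{eq:A_bound}
\log_2A(n,d)\leq(N+1)(9+2n+n\log_2n)\leq n^2N.
\end{equation}

For the lower bound we use the notation of Theorem~\ref{mainthm:torsion}. A primitive T-hypersurface $X$ of degree $d$ is a regular CW complex with at most $c=2^{2n+1}d^n$ cells. The order of the torsion subgroup of $H_q(X)$ divides a non-zero minor of a cellular boundary matrix. The entries of that matrix are $0$ and $\pm1$, so the order is at most $c!$. The set $\mathcal P(X)$ of primes dividing it therefore has at most $\log_2(c!)\leq c^2$ elements. Since $d\leq2n\ell$, we have
$$\log_2(c^2)=4n+2+2n\log_2d\leq n^2\ell\leq L/4 .$$

By Chebyshev's estimate, there are at least $2^{3L/4}$ primes below $2^L$. For each $\kappa$-tuple of them, Theorem~\ref{mainthm:torsion} gives an $X$ such that $\mathcal P(X)$ contains all entries of the tuple. A given set $\mathcal P(X)$ arises in this way from at most $2^{\kappa L/4}$ tuples. So at least $2^{\kappa L/2}$ different sets $\mathcal P(X)$ occur, and
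$$\log_2T(n,d)\geq\frac{\kappa L}{2}\geq\frac{2^{n/90}}{2n^{23}}\,N\geq2^{n/100}N.$$
The last inequality holds because $n/900\geq1+23\log_2n$ for $n\geq10^6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm:nonalg}]
Let $\delta=10^{-6}$ and $D=\lfloor d+\delta(n+d)\rfloor$. For $1\leq i\leq n$ we have $(n+d)/(d+i)\leq n/i$. Using $\log(1+y)\leq\sqrt y$, we get
$$\frac{N(n,D)}{N(n,d)}=\prod_{i=1}^n\frac{D+i}{d+i}\leq\prod_{i=1}^n\Big(1+\frac{\delta n}{i}\Big)\leq\exp(2n\sqrt\delta)\leq2^{n/300}.$$
By (\ref{eq:A_bound}) and $D\leq N(n,D)$, it follows that
$$\log_2\sum_{d'=1}^DA(n,d')\leq2n^2N(n,D)\leq2n^2\,2^{n/300}N(n,d)<2^{n/100}N(n,d).$$
By Theorem~\ref{mainthm:count}, the sum is smaller than $T(n,d)$. Hence the homology of some primitive T-hypersurface of degree $d$ differs from that of the real part of every non-singular real algebraic hypersurface of degree at most $D$.
\end{proof}

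\begin{remark} \label{rem:open}
The T-hypersurfaces of Theorem~\ref{mainthm:torsion} are explicit, but the count does not say which of them are non-algebraic. The method needs many more independent flips than lattice points, and in a simplex this requires large dimension. It therefore says nothing about T-curves in $\RP^2$ or T-surfaces in $\RP^3$. We also do not know whether every primitive T-hypersurface of degree two has the integral homology of a real quadric.
\end{remark}

\end{document}
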